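\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erf}{erf}
\numberwithin{equation}{section}

\title[Time regularity in the parabolic Signorini problem]{Optimal regularity in time in the parabolic Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the gradient of a solution of the parabolic Signorini problem is $1/2$-H\"older continuous jointly in space and time, which is optimal. We also find the optimal modulus of continuity of the positive part of the time derivative, relative to the obstacle, in every dimension, and we identify the points where the time derivative is discontinuous.
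\end{abstract}

\maketitle

\section{Introduction and main results}

Consider, in dimension $n\geq2$, the \emph{parabolic Signorini problem}
\begin{align}
\label{eq:sig1}
\Delta v-\partial_t v=0&\quad\text{in }Q_1^+:=B_1^+\times(-1,0],\\
\label{eq:sig2}
v\geq\phi,\quad \partial_n v\leq0,\quad (v-\phi)\partial_n v=0&\quad\text{on }Q_1':=B_1'\times(-1,0],
\end{align}
with \emph{thin obstacle} $\phi$. It models semipermeable membranes and boundary heat control, see \cite{DL}. By a solution we mean a continuous weak solution in $L_2(Q_1^+)$. Nothing is assumed about its initial or lateral values. The \emph{coincidence set} and the \emph{free boundary} are
$$
\Lambda:=\{v=\phi\}\cap Q_1',\qquad \Gamma:=\partial_{Q_1'}\Lambda .
$$

For $\phi\in H^{2,1}$, the gradient $\nabla v$ is H\"older continuous \cite{AU}, and Danielli, Garofalo, Petrosyan and To \cite{DGPT} showed that it is $C^{1/2}$ in $x$ and $C^{1/4}$ in $t$. For $\phi\in H^{4,2}$, Petrosyan and Zeller \cite{PZ} proved that $\partial_tv$ is locally bounded, and H\"older continuous at regular free boundary points; see \cite{BDGP} for degenerate equations. By interpolation, their bound raises the time exponent of $\nabla v$ to $1/3$. Athanasopoulos, Caffarelli and Milakis \cite{ACM1,ACM2} obtained the H\"older continuity of $\partial_tv$ at points where $\Lambda$ has positive density. They also proved that $v$ is semiconvex in time under assumptions on the initial data, and deduced that $(\partial_tv-\partial_t\phi)^+$ is continuous. For solutions increasing in time, a fine analysis of the free boundary was carried out recently in \cite{CCT}.

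The following solution, with $\phi\equiv0$, limits what can be expected:
\begin{equation}\label{eq:example}
v(x,t)=-\frac{x_n^2}2-\begin{cases}t,&t\leq0,\\ \int_0^t\erf\bigl(x_n/2\sqrt s\bigr)\,ds,&t>0.\end{cases}
\end{equation}
On $\{x_n=0\}$ its time derivative jumps from $-1$ to $0$ at $t=0$, and $\partial_nv=-2\sqrt{t^+/\pi}$. Our first result says that no solution is worse. Throughout,
$$
N:=\|v\|_{L_2(Q_1^+)}+\|\phi\|_{H^{4,2}(Q_1')}.
$$

\begin{theorem}\label{thm:reg}
Let $v$ be a solution of \textup{\eqref{eq:sig1}--\eqref{eq:sig2}} with $\phi\in H^{4,2}(Q_1')$. Then in $Q_{1/2}^+$ we have $|\partial_tv|\leq C_nN$, $\partial_t^2v\geq-C_nN$, and
\begin{equation}\label{eq:half}
|\nabla v(x,t)-\nabla v(y,s)|\leq C_nN\,(|x-y|+|t-s|)^{1/2}.
\end{equation}
\end{theorem}

The exponent $1/2$ is optimal in $t$ by \eqref{eq:example}, and in $x$ by the solution $\Re(x_{n-1}+ix_n)^{3/2}$. The proof of \eqref{eq:half} is in \S\ref{sec:grad}. The other two bounds are proved in \S\ref{sec:bdd} under weaker hypotheses: for the boundedness of $\partial_tv$ it suffices that $\partial_t\phi$ be bounded. Interior semiconvexity for general data was anticipated in the introduction of \cite{ACM1}.

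\medskip
We turn to the continuity of $\partial_tv$. For $0<r\leq1/2$ let
$$
\omega(r):=\begin{cases}|\log r|^{1/2}\exp\bigl(-2|\log r|^{1/2}\bigr),&n=2,\\ |\log r|^{-2/(n-2)},&n\geq3,\end{cases}
$$
and let $\omega(r):=\omega(1/2)$ for $r>1/2$.

\begin{theorem}\label{thm:mod}
Let $v$ be as in Theorem~\ref{thm:reg}. Then $W:=(\partial_tv-\partial_t\phi)^+$ extends continuously to $Q_1^+\cup Q_1'$, vanishes on $\Lambda$, and satisfies
$$
|W(x,t)-W(y,s)|\leq C_nN\,\omega\bigl(|x-y|+|t-s|^{1/2}\bigr)\quad\text{in }Q_{1/2}^+.
$$
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $n\geq2$ there is a solution with $\phi\equiv0$, $\partial_tv\geq0$ and $(0,0)\in\Gamma$ such that $\sup_{Q_r^+}\partial_tv\geq c\,\omega(r)$ for some $c>0$ and all small $r$.
\end{theorem}

Thus $\omega$ is the optimal modulus, up to a constant factor. These theorems are proved in \S\ref{sec:mod} and \S\ref{sec:sharp}. In \S3.2 of the arXiv version of \cite{ACM1}, $W$ is stated to be H\"older continuous (in \cite{ACM3} the result is quoted as continuity). Theorem~\ref{thm:sharp} shows that H\"older continuity fails for general local solutions, even though they are semiconvex in time. Similar moduli are known in the one-phase Stefan problem: Caffarelli and Friedman \cite{CF} obtained $|\log r|^{-\gamma}$ with $\gamma<2/(n-2)$ for $n\geq3$, and $\exp(-|\log r|^\gamma)$ with $\gamma<1/2$ for $n=2$. Our example is a thin analogue of the melting ice balls of \cite{HV,HR}.

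\medskip
Our last result, proved in \S\ref{sec:jump}, decides the continuity of $\partial_tv$ at every point. For $z_0=(x_0,t_0)\in\Lambda$ with $t_0<0$, semiconvexity allows us to define
$$
m(z_0):=\lim_{h\to0+}\frac{(v-\phi)(x_0,t_0-h)}{h}\geq0 .
$$
Let $\cJ$ be the set of such points with $m(z_0)>0$.

\begin{theorem}\label{thm:jump}
Let $v$ be as in Theorem~\ref{thm:reg}, and let $z_0\in\Lambda$, $t_0<0$.
\begin{enumerate}
\item As $z\to z_0$ in $Q_1^+$, the upper limit of $\partial_t(v-\phi)$ is $0$ and its lower limit is $-m(z_0)$. Hence $\partial_tv$ is continuous at $z_0$ if and only if $z_0\notin\cJ$.
\item If $z_0\in\cJ$, the rescalings $r^{-2}(v-\phi)(x_0+rx,t_0+r^2t)$ are locally bounded in $\{t\leq0\}$ as $r\to0$, and each of their limits has the form $q(x)-m(z_0)t$, with $q$ a quadratic form.
\item The set $\cJ$ has $\sigma$-finite $(n-1)$-dimensional parabolic Hausdorff measure, and its projection on the $t$-axis is $\cH^{(n-1)/2}$-null.
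\end{enumerate}
\end{theorem}

In particular, $\partial_tv$ is continuous at every free boundary point, except those with a time-dependent quadratic blowup. The dimension $n-1$ is attained in \eqref{eq:example}.

\subsection*{Notation}
\begin{itemize}
\item We write $x=(x',x_n)$, $z=(x,t)$, and identify $\R^{n-1}$ with $\{x_n=0\}$, the \emph{thin space}. The letter $e$, as a direction, denotes a unit vector in $\R^{n-1}$.
\item $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0]$. For sets, the superscripts $+$ and $'$ denote the parts in $\{x_n>0\}$ and $\{x_n=0\}$. For functions, $g^\pm=\max\{\pm g,0\}$.
\item $\cL=\Delta-\partial_t$, and $G(x,t)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$.
\item The parabolic H\"older spaces $H^{\ell,\ell/2}$ are those of \cite{DGPT,PZ}. For integer $\ell$ the top order conditions are of Lipschitz type.
\item $C$ and $c$ are positive constants depending only on $n$, unless indicated otherwise.
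\end{itemize}

\section{Boundedness of the time derivative and semiconvexity}\label{sec:bdd}

We extend $v$ evenly in $x_n$. Then $v$ is supercaloric in $Q_1$ and caloric in $Q_1\setminus\Lambda$. We will often use the following standard fact: if $g$ is continuous and $\cL g\geq-A$ in $\{g>0\}$, with $A\geq0$, then $\cL g^+\geq-A$ everywhere.

The next proof combines the incremental quotients of \cite{PZ} with the local maximum principle for small exponents. The latter is used for a similar purpose in \cite{FRS}.

\begin{proposition}\label{prop:quot}
Let $v$ be a solution with a continuous obstacle. Let $\xi$ be one of the space-time directions $(e,0)$ or $(0,1)$, and let $\rho<1$, $M\geq0$.
\begin{enumerate}
\item If $|\partial_\xi\phi|\leq M$, then $|\partial_\xi v|\leq M+C_{n,\rho}\|v\|_{L_2(Q_1^+)}$ in $Q_\rho$.
\item If $\partial_\xi^2\phi\geq-M$, then $\partial_\xi^2v\geq-M-C_{n,\rho}\|v\|_{L_2(Q_1^+)}$ in $Q_\rho$.
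\end{enumerate}
\end{proposition}

\begin{proof}
For small $h>0$ and $z\in Q_{(1+\rho)/2}$ put
$$
V_1(z)=\frac{v(z)-v(z-h\xi)}h,\qquad V_2(z)=\frac{v(z)-2v(z-h\xi)+v(z-2h\xi)}{h^2}.
$$
Both are caloric off the thin space. In case (1), if $V_1(z)>M$ at a point of the thin space, then $v(z)>\phi(z-h\xi)+Mh\geq\phi(z)$. So $v$ is caloric near $z$, and $V_1$ is subcaloric there. Hence $(V_1-M)^+$ is subcaloric, and by the same argument so is $(-V_1-M)^+$. In case (2), if $V_2(z)<-M$ at a point of the thin space, then
$$
2v(z-h\xi)>\phi(z)+\phi(z-2h\xi)+Mh^2\geq2\phi(z-h\xi).
$$
So $V_2$ is supercaloric near $z$, and $(-V_2-M)^+$ is subcaloric.

Let $g$ be any of these three subcaloric functions. Translation along $\xi$ preserves $x_n$, so the interior estimates for caloric functions give $g\leq C\|v\|_{L_2}|x_n|^{-k}$ with $k=n/2+5$, uniformly in $h$. The local maximum principle $\sup_{Q_\rho}g\leq C(\iint g^p)^{1/p}$ holds for every $p>0$, see \cite{Lie}. Taking $p=1/(2k)$ we get $\sup_{Q_\rho}g\leq C\|v\|_{L_2}$. Now let $h\to0$.
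\end{proof}

For $\phi\in H^{2,1}$, the main regularity theorem of \cite{DGPT} bounds the interior $H^{3/2,3/4}$ norm of $v$ by the sup norms of $v$ and $\nabla v$ and the $H^{2,1}$ norm of $\phi$. Proposition~\ref{prop:quot} bounds $\partial_tv$ and $\partial_ev$, and it bounds $\partial_n^2v=\partial_tv-\Delta_{x'}v$ from above. Together with $\partial_nv\leq0$ on $Q_1'$ and interior estimates, this bounds $\partial_nv$, and then $v$. Thus
\begin{equation}\label{eq:DGPT}
\|v\|_{H^{3/2,3/4}(Q_\rho^+\cup Q_\rho')}\leq C_{n,\rho}\bigl(\|v\|_{L_2(Q_1^+)}+\|\phi\|_{H^{2,1}(Q_1')}\bigr).
\end{equation}

From now on $\phi\in H^{4,2}$, and we set
$$
u:=v-\phi,\qquad f:=\partial_t\phi-\Delta_{x'}\phi .
$$
Then $\cL u\leq f$, with equality off $\Lambda$. Moreover, $\partial_eu=0$ on $\Lambda$ and $\nabla u=0$ on $\Gamma$. After dividing by $CN$, we may assume that $\|\phi\|_{H^{4,2}}\leq1$, that $f$ is bounded by $1$ and $1$-Lipschitz in $(x,t)$, and that in $Q_{9/10}$
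\begin{equation}\label{eq:norm}
|u|,\ |\nabla u|,\ |\partial_tu|\leq1,\qquad \partial_t^2u\geq-1,\qquad \|u\|_{H^{3/2,3/4}(Q_{9/10}^+)}\leq1 .
\end{equation}
Let $U_h(x,t)=(u(x,t)-u(x,t-h))/h$. As in \cite[Lemma~2.1]{PZ}, $U_h>0$ at a point of the thin space forces $u(x,t)>0$, and $U_h<0$ forces $u(x,t-h)>0$. Therefore
\begin{equation}\label{eq:sub}
\cL U_h^\pm\geq-1,\qquad \cL(\partial_eu)^\pm\geq-1,
\end{equation}
the second inequality because $\partial_eu$ vanishes on $\Lambda$.

We record two more estimates. For $\bar z=(\bar x,\bar t)\in Q_{3/4}'$ and $K\geq1$ let
\begin{equation}\label{eq:resc}
\tilde u(x,t):=\frac{u(\bar x+rx,\bar t+r^2t)}{Kr^2}.
\end{equation}
Subtract from $v$ and $\phi$ the affine Taylor polynomial of $\phi(\cdot,\bar t)$ at $\bar x$, and rescale. Then \eqref{eq:DGPT} gives, for $Rr\leq1/8$,
\begin{equation}\label{eq:scaled}
\|\tilde u\|_{H^{3/2,3/4}(Q_{R/2}^+)}\leq C_{n,R}\Bigl(1+\sup_{Q_R}|\tilde u|\Bigr).
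\end{equation}
Next, let $z\in Q_1^+$, and suppose that $Q_r(z)\cap\{x_n=0\}$ is contained in $\Lambda$ or disjoint from it. Then the odd or the even reflection of $\partial_tu$ solves the heat equation in $Q_r(z)$ with right-hand side bounded by $1$, so
\begin{equation}\label{eq:refl}
|\nabla\partial_tu(z)|\leq C\Bigl(r^{-1}\sup_{Q_r(z)}|\partial_tu|+r\Bigr).
\end{equation}
The same holds for the rescalings \eqref{eq:resc}.

\section{One-sided bounds for tangential derivatives}\label{sec:acf}

Fix $z_0\in Q_{3/4}'$. Let $g$ be continuous in $Q_{7/8}$, with $0\leq g\leq1$ and $\cL g\geq-1$. Move the origin to $z_0$ and fix $\zeta\in C_0^\infty(B_{1/8})$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_{1/16}$. For $0<s\leq s_0$, with $s_0=s_0(n)$ small, put
$$
b(s)^2=\int(\zeta g)^2(x,-s)\,G(x,s)\,dx,\qquad D(s)=\int|\nabla(\zeta g)|^2(x,-s)\,G(x,s)\,dx .
$$

\begin{lemma}\label{lem:gauss}
The function $b$ is continuous, and in the sense of measures
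\begin{equation}\label{eq:logb}
(\log b)'\geq\frac D{b^2}-Cs^{-3/4}\quad\text{on }\{s:b(s)>s^{3/4}\}.
\end{equation}
Moreover, at all points in the domain of $g$ with $|x|^2\leq s$ and $|t|\leq s/2$,
\begin{equation}\label{eq:supb}
g(x,t)\leq C(b(s)+s).
\end{equation}
\end{lemma}

\begin{proof}
By mollification and the lower semicontinuity of the Dirichlet integral, we may assume that $g$ is smooth. We have $\cL(g^2)\geq2|\nabla g|^2-2g$. Multiply by $\zeta^2G$ and integrate by parts. In the terms containing derivatives of $\zeta$ all derivatives can be moved off $g^2$, so these terms are $O(e^{-c/s})$. We obtain $(b^2)'\geq2D-2b-Ce^{-c/s}$, which gives \eqref{eq:logb}.

By Duhamel's formula for $\zeta g$,
$$
g(x,t)\leq\int(\zeta g)(y,-s)\,G(x-y,t+s)\,dy+Cs .
$$
In the stated range $\int G(x-y,t+s)^2G(y,s)^{-1}dy\leq C$, so \eqref{eq:supb} follows from the Cauchy--Schwarz inequality.
\end{proof}

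We will use the Beckner--Kenig--Pipher inequality (see \cite{CK} and \cite[Chapter~12]{CS}): if $\gamma_+,\gamma_-\in W^1_2(\R^n)$ are continuous and nonzero, and $\gamma_+\gamma_-=0$, then
\begin{equation}\label{eq:BKP}
\sum_\pm\frac{\int|\nabla\gamma_\pm|^2G(x,s)\,dx}{\int\gamma_\pm^2G(x,s)\,dx}\geq\frac1s .
\end{equation}
The next lemma is a variant of Caffarelli's two-phase monotonicity formula \cite{Caf,EP}. Applying such formulas to directional derivatives is a known device in obstacle type problems, see \cite{Sha}.

\begin{lemma}\label{lem:onesided}
For $z_0\in Q_{3/4}'$, $0<r\leq c$ and every $e$,
$$
\min\Bigl\{\sup_{Q_r(z_0)}(\partial_eu)^+,\ \sup_{Q_r(z_0)}(\partial_eu)^-\Bigr\}\leq Cr .
$$
\end{lemma}

\begin{proof}
We may assume that $\partial_eu$ vanishes somewhere in $Q_r(z_0)$. Let $b_\pm$ correspond to $g=(\partial_eu)^\pm$. The H\"older bound in \eqref{eq:norm} gives $b_\pm(s)\leq Cs^{1/4}$ for $s\geq r^2$. Hence $b_+b_-\leq Cs$ at every $s\in[r^2,s_0]$ where $\min b_\pm\leq s^{3/4}$, and also at $s=s_0$. On an interval where $\min b_\pm>s^{3/4}$, \eqref{eq:logb} and \eqref{eq:BKP} show that $\log(b_+b_-/s)+Cs^{1/4}$ is nondecreasing. Comparing with the right endpoint of such an interval, we get $b_+b_-\leq Cs$ on all of $[r^2,s_0]$. So one of $b_\pm(2r^2)$ is at most $Cr$, and \eqref{eq:supb} concludes the proof.
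\end{proof}

Integrating along the direction $e=y/|y|$, we obtain the following.

\begin{corollary}\label{cor:half}
If $(x_0,t_0)\in\Lambda\cap Q_{3/4}'$ and $y\in B_c'$, then
$$
\min\{u(x_0+y,t_0),\,u(x_0-y,t_0)\}\leq C|y|^2 .
$$
\end{corollary}

\section{H\"older continuity of the gradient in time}\label{sec:grad}

The estimate \eqref{eq:half} is easy at scales where $u$ grows quadratically. We show that at the first scale where quadratic growth fails, $u$ is monotone in a cone of space-time directions. For $\bar z\in Q_{3/4}'$ and $r\leq1/8$ write $S(r)=\sup_{Q_r(\bar z)}|u|$.

\begin{lemma}\label{lem:cone}
There is $K=K(n)\geq2^{12}$ with the following property. Suppose that
\begin{equation}\label{eq:crit}
S(r)=Kr^2,\qquad S(8r)\leq K(8r)^2,\qquad Q_{r/K}(\bar z)\cap\Gamma\neq\emptyset .
\end{equation}
Then the rescaling \eqref{eq:resc} satisfies $|\partial_t\tilde u|\leq\partial_e\tilde u$ in $Q_{1/2}^+$ for some $e$.
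\end{lemma}

\begin{proof}
Note that $r\leq K^{-1/2}$, because $|u|\leq1$. Suppose that the claim fails for rescalings $\tilde u_j$ with $K_j\to\infty$. The functions $\partial_t\tilde u_j$, the rescaled right-hand sides, and the Lipschitz constants of the latter are bounded by $1/K_j$. By \eqref{eq:scaled}, along a subsequence $\tilde u_j\to u_\infty$ and $\nabla\tilde u_j\to\nabla u_\infty$ uniformly in $Q_4^+$. The limit is independent of $t$ and harmonic in $B_4^+$, with $\sup_{B_1^+}|u_\infty|=1$ and $u_\infty(0)=|\nabla u_\infty(0)|=0$. Such a function cannot depend on $x_n$ alone, so $\partial_eu_\infty\not\equiv0$ for some $e$. By Lemma~\ref{lem:onesided}, $\partial_eu_\infty$ does not change sign. Replacing $e$ by $-e$ if necessary, we get $\partial_eu_\infty>0$ in $B_4^+$.

Let $\delta=(2n)^{-1/2}$ and $\xi=(e,\pm1)$. For some $c_0>0$ and all large $j$,
$$
\partial_\xi\tilde u_j\geq-c_0/2\ \text{ in }Q_3,\qquad \partial_\xi\tilde u_j\geq c_0\ \text{ in }Q_3\cap\{|x_n|\geq\delta\}.
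$$
We conclude by a barrier argument, as in \cite{ACS,DGPT}. Fix $(y,s)\in Q_{1/2}$ with $0<y_n<\delta$ and $s<0$. For small $h>0$ consider
$$
g(z)=\frac{\tilde u_j(z+h\xi)-\tilde u_j(z)}h+c_0\bigl(|x'-y'|^2+s-t-nx_n^2\bigr)
$$
in the box $\{|x'-y'|<1,\ |x_n|<\delta,\ s-1<t\leq s\}$. Then $g\geq0$ on the parabolic boundary of the box and on the coincidence set of $\tilde u_j$. Off the coincidence set, $\cL g\leq2/K_j-c_0\leq0$. So $g(y,s)\geq0$, and letting $h\to0$ gives $\partial_\xi\tilde u_j(y,s)\geq0$. Thus $\partial_e\tilde u_j\pm\partial_t\tilde u_j\geq0$ in $Q_{1/2}^+$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:conegrad}
Under the hypotheses of Lemma~\ref{lem:cone},
$$
|\nabla\tilde u(x,t)-\nabla\tilde u(x,t-h)|\leq C\sqrt h\quad\text{for }(x,t)\in Q_{1/8}^+,\ 0<h\leq1/64 .
$$
\end{lemma}

\begin{proof}
Let $\Gamma_s$ be the boundary of $\{\tilde u(\cdot,0,s)>0\}$ in $\R^{n-1}$, and let
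$$
d(s)=\min\{1/8,\dist(x,\Gamma_s)\},\qquad -1/4<s\leq0 .
$$
Since $\nabla\tilde u(\cdot,s)=0$ on $\Gamma_s$, \eqref{eq:scaled} gives
\begin{equation}\label{eq:gradd}
|\nabla\tilde u(\cdot,s)|\leq C\bigl(d(s)+|\cdot-\,x|\bigr)^{1/2}\quad\text{in }B_{1/2}^+.
\end{equation}
On the set $B_{d(s)}(x)\cap\{x_n=0\}$, which is connected or empty, $\tilde u(\cdot,s)$ is either positive or identically zero. By Lemma~\ref{lem:cone},
$$
\tilde u(y-|s-s'|e,s)\leq\tilde u(y,s')\leq\tilde u(y+|s-s'|e,s).
$$
Hence the same alternative holds at time $s'$ in the ball of radius $d(s)-|s-s'|$. In particular, $d$ is $1$-Lipschitz.

Put $d=d(t)$. If $d\leq8h$, the claim follows from \eqref{eq:gradd} at the times $t$ and $t-h$. If $d>8h$, consider $Z=B_{d/2}(x)\times[t-d/2,t]$. Its thin part is contained in the coincidence set or disjoint from it, and $|\partial_t\tilde u|\leq\partial_e\tilde u\leq C\sqrt d$ in $Z$. For $s\in[t-h,t]$ we have $Q_{d/2}(x,s)\subset Z$, so \eqref{eq:refl} gives $|\nabla\partial_t\tilde u(x,s)|\leq C/\sqrt d$. Integrating in $s$, we get the bound $Ch/\sqrt d\leq C\sqrt h$.
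\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
In view of \eqref{eq:norm} and the regularity of $\phi$, it remains to show that
\begin{equation}\label{eq:goal}
|\nabla u(x,t)-\nabla u(x,t-\rho^2)|\leq C\rho\quad\text{for }(x,t)\in Q_{1/2}^+,\ 0<\rho\leq\frac1{16K}.
\end{equation}
If $Q_{2\rho}(x,t)$ does not meet $\Gamma$, then \eqref{eq:refl} gives $|\nabla\partial_tu|\leq C/\rho$ on $\{x\}\times[t-\rho^2,t]$, and \eqref{eq:goal} follows.

Otherwise, take $(x_0,t_0)\in\Gamma\cap Q_{2\rho}(x,t)$ and put $\bar z=(x_0,t)$. The cylinder $Q_{2\rho}(\bar z)$ contains $(x_0,t_0)$ and both points in \eqref{eq:goal}. If $S(r)<Kr^2$ for $r=2K\rho$, then \eqref{eq:scaled} gives $|\nabla u|\leq C\rho$ in $Q_{2\rho}(\bar z)$, and we are done. If not, let $r$ be the largest number in $[2K\rho,1/8]$ with $S(r)\geq Kr^2$. Then $r\leq K^{-1/2}\leq1/64$, and \eqref{eq:crit} holds. By Lemma~\ref{lem:conegrad}, the left-hand side of \eqref{eq:goal} is at most $Kr\cdot C\rho/r=CK\rho$.
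\end{proof}

\section{Modulus of continuity of the time derivative}\label{sec:mod}

The modulus $\omega$ arises as follows. For $0<b\leq1$ put $\ell=\ell(b)=1+\log(1/b)$ and
\begin{equation}\label{eq:F}
F(b)=\begin{cases}\ell+\log\ell+A,&n=2,\\ Ab^{-(n-2)/2},&n\geq3,\end{cases}\qquad \Psi(b)=\int_b^1F(\lambda)\frac{d\lambda}\lambda,
\end{equation}
where $A$ is a constant, positive if $n\geq3$. As $b\to0$, $\Psi(b)$ is comparable to $b^{-(n-2)/2}$ if $n\geq3$, while $\sqrt{2\Psi(b)}=\ell+\log\ell+O(1)$ if $n=2$. Hence, as $s\to0$,
\begin{equation}\label{eq:Psi}
\Psi(b)=\log(1/s)+O(1)\quad\Longrightarrow\quad c\,\omega(\sqrt s)\leq b\leq C\omega(\sqrt s),
\end{equation}
with constants depending also on $A$ and on the $O(1)$ term. Since $\Psi$ is decreasing near $0$, one-sided bounds on $\Psi(b)$ give one-sided bounds on $b$.

We need a Poincar\'e inequality with the exact leading constant for $n=2$.

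\begin{lemma}\label{lem:cap}
Let $0<\rho\leq\sqrt s$, and let $E\subset B_\rho'$ have at least half the measure of $B_\rho'$. Let $\gamma\geq0$ be Lipschitz with compact support, and $\gamma\leq\theta$ on $E$. If $b^2=\int\gamma^2G(x,s)\,dx$ and $D=\int|\nabla\gamma|^2G(x,s)\,dx$, then
$$
b\leq\theta+\sqrt{XsD},\qquad X=\begin{cases}\log(s/\rho^2)+C,&n=2,\\ C(s/\rho^2)^{(n-2)/2},&n\geq3.\end{cases}
$$
\end{lemma}

\begin{proof}
By scaling, let $s=1$. Split $D=D_1+D_2$ into the integrals over $B_\rho$ and over its complement. Let $\gamma_r$ be the mean of $\gamma$ on $\partial B_r$, and put $\bar\gamma=\int\gamma G$ and $P(r)=\int_{|x|>r}G$. Then
$$
\bar\gamma=\gamma_\rho-\int_0^\rho\gamma_r'(1-P)\,dr+\int_\rho^\infty\gamma_r'P\,dr .
$$
The trace and Poincar\'e inequalities in $B_\rho$ give $\gamma_\rho\leq\theta+C(\rho^{2-n}D_1)^{1/2}$. The first integral is at most $CD_1^{1/2}$ in absolute value. The second is at most $(YD_2)^{1/2}$, where $Y=\int_\rho^\infty P^2/|P'|\,dr$. If $n\geq3$, then $Y\leq C\rho^{2-n}$. If $n=2$, then $P=e^{-r^2/4}$ and $Y\leq2\log(1/\rho)+C$. By the Cauchy--Schwarz inequality,
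$$
\bar\gamma\leq\theta+\bigl((Y+C\rho^{2-n})D\bigr)^{1/2}.
$$
Finally, $b^2\leq\bar\gamma^2+2D$ by the Gaussian Poincar\'e inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
We first show that for $z_0\in\Lambda\cap Q_{3/4}'$ and $r\leq c$,
\begin{equation}\label{eq:decay}
\partial_tu\leq C\omega(r)\quad\text{in }\{|x-x_0|\leq r,\ |t-t_0|\leq r^2\}\cap Q_1^+.
\end{equation}
Move the origin to $z_0$, and let $b$, $D$ be as in \S\ref{sec:acf} for $g=U_h^+$. As in \cite{ACM1}, the starting point is semiconvexity in time. For $h\leq s\leq s_0$ it gives
$$
U_h(x,-s)\leq\frac{u(x,0)-u(x,-s)}s+s .
$$
Since $u\geq0$ on the thin space, Corollary~\ref{cor:half} shows that for every $\rho\leq\sqrt s$
$$
g(\cdot,-s)\leq\theta:=C\rho^2/s+s\quad\text{on at least half of }B_\rho'.
$$
Suppose that $b=b(s)>s^{3/4}$, with $s_0$ small. If $n\geq3$, choose $\rho^2=csb$, so that $\theta\leq b/2$. If $n=2$, choose $\rho^2=csb/\ell$, so that $\theta\leq b/(2\ell)$. In both cases Lemma~\ref{lem:cap} gives $sD/b^2\geq1/F(b)$, with $F$ as in \eqref{eq:F} and $A=A(n)>0$. For $n=2$ we use here that
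$$
\frac{(1-1/(2\ell))^2}{\ell+\log\ell+C}\geq\frac1{\ell+\log\ell+A}.
$$

Consider the set of $s\in[h,s_0]$ where $\Psi(b(s))<\log(1/s)$. There $b\geq c\,\omega(\sqrt s)>s^{3/4}$ by \eqref{eq:Psi}, and $F(b)\leq C\log(1/s)$. So \eqref{eq:logb} gives on this set
$$
\bigl(\Psi(b(s))+\log s\bigr)'\leq Cs^{-3/4}\log(1/s),
$$
and the right-hand side is integrable. At the right endpoint of each component of the set, $\Psi(b)+\log s$ is at least $\log s_0$. It follows that $\Psi(b(s))\geq\log(1/s)-C$ on all of $[h,s_0]$, and hence $b(s)\leq C\omega(\sqrt s)$. Now apply \eqref{eq:supb} with $s=2r^2$ and let $h\to0$. This proves \eqref{eq:decay}.

Let $z_1,z_2\in Q_{1/2}^+$, with $t_2\leq t_1$, and suppose that $\delta=|x_1-x_2|+|t_1-t_2|^{1/2}$ is small. Put $d=\delta/\omega(\delta)$. Then $d\geq2\delta$, and $\omega(2d)\leq C\omega(\delta)$ in every dimension. If $Q_d(z_1)$ meets $\Lambda$, then $W(z_1),W(z_2)\leq C\omega(2d)$ by \eqref{eq:decay}. If not, then $\cL\partial_tu=\partial_tf$ in $Q_d(z_1)$, and interior estimates give $|\partial_tu(z_1)-\partial_tu(z_2)|\leq C\delta/d=C\omega(\delta)$. This proves the estimate. By \eqref{eq:decay}, the continuous extension of $W$ vanishes on $\Lambda$. The statements in all of $Q_1^+\cup Q_1'$ follow by translation and scaling.
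\end{proof}

\section{Optimality of the modulus}\label{sec:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Step 1: the solution.} Let $\Omega=B_2'\times(-1,1)$ and $\phi=1-t^+-|x'|^2$. For $t\leq0$ let $v$ be the solution $v_0$ of the stationary thin obstacle problem in $\Omega$ with zero boundary values. For $t>0$ let $v$ solve the parabolic problem with zero lateral values and initial value $v_0$, see \cite{DL}. By uniqueness, $v$ is even in $x_n$ and radial in $x'$. By comparison,
$$
v\geq0,\qquad v(\cdot,t)-h\leq v(\cdot,t+h)\leq v(\cdot,t)\quad(h>0).
$$
So for $t>0$ the function $u=v-\phi$ satisfies $0\leq w:=\partial_tu\leq1$. As $w=1$ on $\{x_n=1\}$, we have $w>0$ in $\Omega^+$. Moreover, $\partial_nv\leq0$ on $\partial\Omega^+$. The maximum principle, applied first to $\partial_nv_0$ and then to $\partial_nv$, gives $\partial_nv\leq0$ in $\Omega^+$.

There is no contact for $t>1$. There is contact at some positive time. Otherwise, by the continuity of $\partial_nv$, the function $v_0$ would be harmonic in $\Omega$ and hence zero, whereas $v_0(0)\geq1$. Let $T>0$ be the last time of contact. For $t>T$, $v$ is smooth and $\partial_nv=0$ on the thin space, so $\partial_n^2v\leq0$ there. Thus on the thin space
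$$
\Delta_{x'}u=\partial_tv-\partial_n^2v+2(n-1)\geq1 .
$$
By radial symmetry $u(x',0,t)\geq|x'|^2/(2n-2)$ for $t>T$, and by continuity also for $t=T$. So the last contact is at $x=0$.

Shift time so that $T$ becomes $0$. Using also Corollary~\ref{cor:half} and the symmetry, we have for small $|x'|$
\begin{equation}\label{eq:nondeg}
c|x'|^2\leq u(x',0,0)\leq C|x'|^2 .
\end{equation}
Near the origin, $u-(n-\frac32)x_n^2$ is a solution with zero obstacle and time derivative $w$. Up to a rescaling, it is therefore enough to prove that $\sup_{Q_r}w\geq c\,\omega(r)$.

\emph{Step 2: the flux.} By Theorem~\ref{thm:mod}, $w$ is continuous and vanishes on $\Lambda$. In particular, $w(0,-s)=0$ for small $s\geq0$. Let $a(s)$ be the largest $|x'|$ with $u(x',0,-s)=0$. It is nondecreasing in $s$. At such a point $u(x',0,0)=\int_{-s}^0w\,dt$, so \eqref{eq:nondeg} gives first $a(s)^2\leq Cs$, and then $a(s)^2=o(s)$.

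We have $\cL u=2n-3-\mu_t$, where $\mu_t\geq0$ is the measure on the thin space with the continuous density $-2\partial_nu(\cdot,0+,t)$, and $\mu_0=0$. Hence $\cL w=\nu:=-\partial_t\mu_t$, and $\nu\geq0$ because $w=w^+$ is subcaloric. We regard $\nu$ as a measure in the variables $(y,\sigma)$, where $\sigma=-t$. It is carried by $\{|y|\leq a(\sigma)\}$ and does not charge time slices. Put
$$
M(s)=\nu(\{0<\sigma<s\})=\mu_{-s}(\R^n),\qquad L(s)=\iint_{0<\sigma<s}G(y,\sigma)\,d\nu .
$$
Since $w(0,0)=0$, Duhamel's formula for $\zeta w$ gives
\begin{equation}\label{eq:LI}
L(s)=\int(\zeta w)(y,-s)\,G(y,s)\,dy+O(e^{-c/s}).
\end{equation}
So $L$ is finite, continuous and nondecreasing, with $L(0)=0$. By Hopf's lemma $w\geq c|x_n|$ near the origin, so $L(s)\geq c\sqrt s$ for small $s$.

\emph{Step 3: $a(s)^n\leq CM(s)$ for small $s$.} Let $a=a(s)>0$ and $V=u(\cdot,0)-u(\cdot,-s)\geq0$. Let $p$ be the Green potential of $\mu_{-s}$ in $B_{2a}$. Then $V+p\geq0$, and in $B_{2a}$
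$$
\Delta(V+p)=w(\cdot,0)-w(\cdot,-s)=o(1)\quad\text{as }s\to0 .
$$
At a contact point with $|x'|=a$ we have $V\geq ca^2$ by \eqref{eq:nondeg}. By the Harnack inequality, $V+p\geq ca^2$ in $B_a$. On $B_{\delta a}'$ we have $V\leq u(\cdot,0)\leq C\delta^2a^2$. Fixing a small $\delta$, we get $p\geq ca^2$ on $B_{\delta a}'$. The mean of $p$ over $B_{\delta a}'$ is at most $Ca^{2-n}M(s)$, which proves the claim.

\emph{Step 4: an integral inequality.} Fix a small $s_1$. Near the origin,
$$
w(x,-s)=w_0(x,-s)-\iint_{s<\sigma<s_1}G(x-y,\sigma-s)\,d\nu,
$$
with $w_0$ caloric. Put $x=0$. For $s=0$ we find $w_0(0,0)=L(s_1)$, and then for small $s>0$
$$
\iint_{s<\sigma<s_1}\bigl[G(y,\sigma-s)-G(y,\sigma)\bigr]d\nu\leq L(s)+Cs .
$$
Integrate over $s\in(0,S)$. The left-hand side becomes the $\nu$-integral of
$$
\int_{(\sigma-S)^+}^\sigma\bigl[G(y,\tau)-G(y,\sigma)\bigr]d\tau .
$$
For $\sigma\leq S$ this quantity equals
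$$
\Phi(y,\sigma):=\int_0^\sigma G(y,\tau)\,d\tau-\sigma G(y,\sigma)\geq\begin{cases}\frac1{4\pi}\bigl(\log(\sigma/|y|^2)-C\bigr),&n=2,\\ c|y|^{2-n},&n\geq3,\end{cases}
$$
where we used that $|y|^2/\sigma$ is small on the support of $\nu$. In particular, $\Phi\geq1$ there. For $\sigma>S$ the quantity is nonnegative. Indeed, $\tau\mapsto G(y,\tau)-G(y,\sigma)$ changes sign at most once on $(0,\sigma)$, from negative to positive, and its integral over $(0,\sigma)$ is $\Phi>0$. Therefore, for small $S$,
\begin{equation}\label{eq:key}
\iint_{0<\sigma<S}\Phi\,d\nu\leq\int_0^S\bigl(L(\sigma)+C\sigma\bigr)d\sigma\leq CSL(S).
\end{equation}

If $n\geq3$, \eqref{eq:key} gives $a(S)^{2-n}M(S)\leq CSL(S)$, so $a(S)^2\leq CSL(S)$ by Step~3. If $n=2$, the bound $\Phi\geq1$ and Step~3 give $a(S)^2\leq CM(S)\leq CSL(S)$. This holds for all small $S$, so $\Phi\geq c\,\ell(L(S))$ on the support of $\nu$ in $\{\sigma<S\}$. A second use of \eqref{eq:key} yields
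$$
a(S)^2\leq CM(S)\leq CSL(S)/\ell(L(S)).
$$
Insert these bounds for $a$ into the lower bound for $\Phi$, and recall that $G(y,\sigma)\leq(4\pi\sigma)^{-n/2}$. In all dimensions we obtain
$$
\Phi(y,\sigma)\geq\sigma F(L(\sigma))\,G(y,\sigma)\quad\text{on the support of }\nu,
$$
with $F$ as in \eqref{eq:F} for a suitable $A$, which may be negative when $n=2$. Thus there is $s_2>0$ such that $F(L)>0$ on $(0,s_2]$ and
\begin{equation}\label{eq:key2}
\int_0^S\sigma F(L(\sigma))\,dL(\sigma)\leq\int_0^S\bigl(L(\sigma)+C\sigma\bigr)d\sigma\quad\text{for all }S\leq s_2 .
\end{equation}

\emph{Step 5: conclusion.} By the layer cake formula, \eqref{eq:key2} with $S=s_2$ remains true if both integrands are multiplied by a nonincreasing function $\kappa\geq0$. Given $s<s_2$, take $\kappa(\sigma)=1/(\bar\sigma L(\bar\sigma))$, where $\bar\sigma=\max\{\sigma,s\}$. Using $L(\sigma)\geq c\sqrt\sigma$ on the right-hand side, we get
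$$
\Psi(L(s))-\Psi(L(s_2))=\int_s^{s_2}F(L)\frac{dL}L\leq\log\frac1s+C .
$$
By \eqref{eq:Psi}, $L(s)\geq c\,\omega(\sqrt s)$. Finally, let $r=\sqrt s\log(1/s)$. Then $\omega(r)\leq C\omega(\sqrt s)$, and \eqref{eq:LI} gives $L(s)\leq\sup_{Q_r}w+Cs$. Hence $\sup_{Q_r}w\geq c\,\omega(r)$ for all small $r$.
\end{proof}

\section{Discontinuities of the time derivative}\label{sec:jump}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
By translation and scaling we may assume that $z_0\in Q_{1/2}'$ and that \eqref{eq:norm} holds. Write $m=m(z_0)$.

(1) The upper limit is at most $0$ by Theorem~\ref{thm:mod}. By semiconvexity, $\partial_tu(z)\geq U_h(z)-h$. Letting $z\to z_0$ and then $h\to0$, we see that the lower limit is at least $-m$. Conversely, $U_h(z_0)$ and $U_h(x_0,t_0+h)$ are limits of averages of $\partial_tu$ over time segments in $Q_1^+$ close to $z_0$. The first tends to $-m$ as $h\to0$, and the second is nonnegative. This gives the two opposite inequalities.

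(2) Let $m>0$. Then $z_0\in\Gamma$. Take $\bar z=z_0$ in \S\ref{sec:grad}, and suppose that $S(r)\geq Kr^2$ for some $r\leq1/8$. The largest such $r$ satisfies \eqref{eq:crit}. By Lemma~\ref{lem:cone} and \eqref{eq:scaled},
$$
|\partial_t\tilde u|\leq\partial_e\tilde u\leq C(|x|+|t|^{1/2})^{1/2}\quad\text{in }Q_{1/2}^+,
$$
which forces $m=0$. Hence $S(r)\leq Kr^2$ for all $r\leq1/8$. By \eqref{eq:scaled}, the rescalings in (2) are precompact for locally uniform convergence in $\{t\leq0\}$.

Let $u_0$ be a limit. Then $u_0(0,t)=-mt$, and $\partial_tu_0\geq-m$ by (1). By \eqref{eq:sub}, the function $\bigl(u_0(x,t-1)-u_0(x,t)\bigr)^+$ is subcaloric. It is at most $m$, and it equals $m$ at the origin. By the strong maximum principle it equals $m$ for all $t\leq0$. Together with $\partial_tu_0\geq-m$, this gives $u_0=q(x)-mt$ with $q=u_0(\cdot,0)$. Since $q\geq0$ on the thin space, $u_0>0$ there for $t<0$. So $\cL u_0=f(z_0)$ in $\{t<0\}$, and $\Delta q$ is constant. As $|q|\leq K|x|^2$, $q$ is a quadratic form.

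(3) For $z_0\in\cJ$ and $\epsilon>0$ there is $r_\epsilon(z_0)>0$ such that
\begin{equation}\label{eq:clean}
t_0-t\leq\epsilon|x-x_0|^2\quad\text{for all }(x,t)\in\Lambda\cap Q_{r_\epsilon(z_0)}(z_0).
\end{equation}
Otherwise, rescaling by $r=(t_0-t)^{1/2}$ along a sequence of counterexamples, we would obtain a limit $u_0$ vanishing at a point $(x',0,-1)$. This is impossible by (2).

The rest is a covering argument of the kind used in \cite{FRS,CCT}. By \eqref{eq:clean} with $\epsilon=1$, $\cJ$ is a countable union of sets $E$ in which any two points satisfy $|t-s|\leq|x-y|^2$. Each $E$ is a graph over a subset of $B_1'$, Lipschitz for the parabolic distance. So it has finite $(n-1)$-dimensional parabolic Hausdorff measure.

Fix such an $E$ and $\epsilon>0$. The sets $E_j=\{z\in E:r_\epsilon(z)\geq1/j\}$ increase to $E$. Cover $B_1'$ by $C\delta^{1-n}$ cubes of diameter $\delta<1/(2j)$. By \eqref{eq:clean}, the times of the points of $E_j$ over one cube lie in an interval of length $\epsilon\delta^2$. Hence the projection of $E_j$ on the $t$-axis has $\cH^{(n-1)/2}$-measure at most $C\epsilon^{(n-1)/2}$. Let $j\to\infty$, and then $\epsilon\to0$.
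\end{proof}

\begin{corollary}\label{cor:ae}
Let $v$ be as in Theorem~\ref{thm:reg}, and let $n=2$ or $3$. Then for almost every $t\in(-1,0)$, $\partial_tv$ is continuous at all points of $(B_1^+\cup B_1')\times\{t\}$.
\end{corollary}

\begin{proof}
Off $\Lambda$ the solution is smooth. On $\Lambda$ apply Theorem~\ref{thm:jump}, noting that $(n-1)/2\leq1$.
\end{proof}

\begin{remark}
For the classical parabolic obstacle problem in one space dimension, continuity of the time derivative at almost every time is due to Blanchet, Dolbeault and Monneau \cite{BDM}. We do not claim that the exponent $(n-1)/2$ in Theorem~\ref{thm:jump} is optimal, and we do not know whether Corollary~\ref{cor:ae} holds for $n\geq4$.
\end{remark}

\end{document}
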